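\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RE}{\mathsf{RE}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\shP}{\mathsf{\#P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}
\title{Undecidability and 3-manifolds and mapping degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm decides whether one closed, oriented 3-manifold
admits a map of degree one to another, nor whether it admits a map of non-zero
degree. Both problems are as hard as the halting problem for suitable fixed
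targets. For degree one, the target can be any Nil manifold and the domain can
be hyperbolic. When the target is the Heisenberg manifold, the squarefree
degrees can form any recursively enumerable set of squarefree integers, and
the existence of a map of non-zero degree is equivalent to Hilbert's tenth
problem over $\Q$. We also construct a virtually nilpotent group $G$ such that
it is undecidable whether the fundamental group of a homology 3-sphere surjects
onto $G$. For finite, non-abelian simple groups, Kuperberg and Samperton showed
that this problem is $\NP$-complete.

Our reductions use one gadget. Surgery on the boundary of a suitable embedded
surface changes the degree of every map to a Nil manifold by a multiple of a
square. Since a sum of squares vanishes only when each term does, a condition
on the degree can impose any number of Diophantine equations.
\end{abstract}

\maketitle

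\section{Introduction}

\subsection{Statement of results}

For closed, connected, oriented 3-manifolds $M$ and $N$, let
\[ D(M,N) = \{\deg f \mid f:M \to N\} \subseteq \Z. \]
One says that $M$ \emph{dominates} $N$ if $D(M,N) \ne \{0\}$, and that $M$
\emph{1-dominates} $N$ if $1 \in D(M,N)$. These relations are a basic way to
compare 3-manifolds \cite{Wang}. When $N$ is aspherical, they are questions
about homomorphisms $\pi_1(M) \to \pi_1(N)$. Kuperberg and Samperton \cite{KS}
showed that homomorphisms from 3-manifold groups to a fixed finite, non-abelian
simple group can simulate Boolean circuits. Our main result is that with a
suitable infinite target, they can simulate unbounded computation.

We keep to the following ground rules.
\begin{itemize}
\item The input is an oriented triangulation of $M$. The target is fixed, so
that all of the difficulty comes from $M$.
\item The input carries no marked curves or boundary conditions. If we could
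demand that certain curves be killed, then we would be studying arbitrary
finitely presented groups. For 3-manifolds themselves, the word problem and the
homeomorphism problem are decidable \cite{AFW,Kuperberg}.
\item When we can, we make $M$ hyperbolic.
\end{itemize}

A decision problem is \emph{$\RE$-complete} if it is equivalent to the halting
problem; see Section~\ref{ss:re}. Such a problem is undecidable. We let $N_1$
be the \emph{Heisenberg manifold}, the circle bundle over the torus with Euler
number one.

\begin{theorem}\label{th:main}
Let $N$ be a fixed closed, oriented 3-manifold with Nil geometry. Then it is
$\RE$-complete to decide whether a closed, oriented, hyperbolic 3-manifold $M$
admits a degree-one map to $N$. If $N = N_1$, then this remains true when $M$
also fibers over the circle, with a fiber of a certain fixed genus.
\end{theorem}

Liu \cite{Liu} proved that each $M$ 1-dominates only finitely many prime
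3-manifolds. By Theorem~\ref{th:main}, this finite list cannot be computed from
$M$. Gadgil \cite{Gadgil} proved that $M$ 1-dominates $N$ if and only if $M$ is
obtained from $N$ by surgery on a link with unknotted components. So that
relation is undecidable too.

Undecidability is already present in a single manifold.

\begin{theorem}\label{th:sets}
Let $A \subseteq \Z$ be any recursively enumerable set.
\begin{enumerate}
\item There is a closed hyperbolic 3-manifold $M$ such that
$A \subseteq D(M,N_1)$, and such that every squarefree element of $D(M,N_1)$
lies in $A$. In particular, $D(M,N_1)$ need not be recursive.
\item There is a one-cusped hyperbolic 3-manifold $X$, with a basis
$\mu,\lambda$ for the homology of its cusp, such that the Dehn filling $X(n)$
along $\mu - n\lambda$ 1-dominates $N_1$ if and only if $n \in A$.
\end{enumerate}
\end{theorem}

For maps of non-zero degree we obtain the following.

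\begin{theorem}\label{th:nonzero}
Let the input $M$ be a closed, oriented 3-manifold.
\begin{enumerate}
\item There is a fixed closed, oriented 3-manifold $N$ such that it is
$\RE$-complete to decide whether $M$ dominates $N$.
\item Deciding whether $M$ dominates $N_1$ is equivalent, by computable
reductions in both directions, to deciding whether a system of polynomial
equations has a rational solution.
\end{enumerate}
\end{theorem}

Finally we drop the degree and return to the question of \cite{KS}.

\begin{theorem}\label{th:quotient}
There is a fixed finitely presented, virtually nilpotent group $G$ such that it
is $\RE$-complete to decide whether the fundamental group of a hyperbolic
homology 3-sphere surjects onto $G$.
\end{theorem}

Here is the idea for the target $N_1$. A map from $M_0 = \#^d(S^1 \times S^2)$
to $N_1$ determines two classes $x,y \in H^1(M_0) = \Z^d$. Every pair occurs,
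always with degree zero. An embedded surface $S$ with one boundary curve
determines an alternating form $\omega_S$ on $\Z^d$, and every form occurs.
After $-1/n$ surgery on $\partial S$, every pair $(x,y)$ still comes from a map,
but the degree has increased by $n\,\omega_S(x,y)^2$. So we can build a
manifold for which the degree is
\[ \omega_0(x,y)^2 + 2\omega_1(x,y)^2 + \dots + 2\omega_k(x,y)^2. \]
This equals 1 exactly when $\omega_0(x,y) = \pm 1$ and the other forms vanish.
Such conditions can express any Diophantine equation.

Three further issues arise in the full proofs.
\begin{itemize}
\item The group of a general Nil manifold is only virtually nilpotent. We use
surgeries that its finite quotient cannot see.
\item For Theorem~\ref{th:sets}, the equations must hold whatever the degree
is. We impose them by cup products. This creates new cohomology classes, and we
use an orientation-reversing symmetry to keep them from affecting the degree.
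\item Theorem~\ref{th:quotient} does not mention degrees. However, a map to
$N_1$ has degree zero if it lifts to a free nilpotent group of class three. We
apply this in a finite cover of the homology sphere.
\end{itemize}

\subsection{Related work}

Kuperberg and Samperton \cite{KS} proved that for a fixed finite, non-abelian
simple group $G$, finding a surjection $\pi_1(M) \to G$ is $\NP$-complete for
homology 3-spheres, and counting such quotients is $\shP$-complete. We borrow
their plan of simulating a computation by gadgets that preserve homology.
Later work includes dichotomy theorems of Samperton and Wei\ss{} \cite{SW} for
counting homomorphisms to finite groups, and of Galindo \cite{Galindo} for
quantum invariants. All of these problems are computable. See \cite{AFW,Lackenby}
for surveys of the many decidable problems about 3-manifolds. We know of no
earlier undecidability result for mapping degrees in dimension three.

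Hilbert's tenth problem is a familiar source of undecidability for nilpotent
groups, where commutators simulate multiplication. Roman'kov \cite{Romankov}
used it for equations in free nilpotent groups, and Duchin, Liang, and Shapiro
\cite{DLS} for systems of equations in the Heisenberg group. Remeslennikov
\cite{Remeslennikov} used it for surjections between nilpotent groups. The
encoding in Section~\ref{ss:forms} is in this tradition. The same source gives
undecidable problems in high-dimensional homotopy theory
\cite{CKMVW,Weinberger}. In those settings the equations can be imposed as
relators or cells, which is not possible in a closed 3-manifold.

Fundamental classes of 3-manifolds in the homology of nilpotent groups were
studied by Turaev \cite{Turaev} and by Cochran, Gerges, and Orr \cite{CGO}. For
the target $N_1$, our surgery formula (Lemma~\ref{l:gadget}) is in substance
Morita's formula \cite{Morita} for the second Johnson homomorphism of a
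separating twist, read in the bordism language of Heap \cite{Heap}. Our
contribution is to use its sign to impose equations. We also use the
realization of cup products by Sullivan \cite{Sullivan}, in the form of
Matveev's Borromean surgery \cite{Matveev}. We make manifolds hyperbolic by the
method of Myers \cite{Myers} and Boileau--Wang \cite{BW}.

Neofytidis, Wang, and Wang \cite{NWW} asked which sets of integers are sets of
mapping degrees. Costoya, Mu\~noz, and Viruel \cite{CMV} realized every finite
set that contains zero, and L\"oh and Uschold \cite{LU} observed that degree
sets are recursively enumerable. Theorem~\ref{th:sets} shows that there is no
other restriction on the squarefree degrees, even in dimension three.

\section{Computability and equations}

\subsection{Recursively enumerable sets}\label{ss:re}

A set is \emph{recursively enumerable}, or in $\RE$, if an algorithm lists its
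elements. A decision problem is \emph{$\RE$-complete} if its positive instances
form a set in $\RE$, and if every $A \subseteq \Z$ in $\RE$ reduces to it by a
computable map of instances. Our problems are all in $\RE$. Indeed, we can list
$D(M,N)$ by listing simplicial maps from barycentric subdivisions of $M$, and a
surjection between finitely presented groups has a finite certificate. So only
the reductions need proof.

A \emph{quadratic system} $\Phi$ in unknowns $s = (s_1,\dots,s_r)$ is a finite
list of equations
\begin{equation}\label{e:system}
\sum_{i,j=0}^r c_{ij}s_is_j = 0, \qquad c_{ij} \in \Z,
\end{equation}
with the convention that $s_0 = 1$. Any polynomial system becomes quadratic if
we add unknowns for products. We always assume that $r \ge 4$.

\begin{lemma}\label{l:mrdp}
Let $A \subseteq \Z$ be in $\RE$ and let $m \ge 1$. There is a quadratic system
$\Phi$ such that $A$ is the set of values of $s_1$ on its integer solutions,
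and such that every solution in $\frac1m\Z^r$ is integral.
\end{lemma}

\begin{proof}
By the theorem of Davis, Putnam, Robinson, and Matiyasevich
\cite{Matiyasevich}, $A$ is the set of first coordinates of the integer zeros of
an integer polynomial. Choose $k$ with $2^k > m$. Make the equation into a
quadratic system by adding unknowns for monomials, including the $k$th power of
each original unknown. A rational number whose $k$th power lies in $\frac1m\Z$
is an integer. So in a solution in $\frac1m\Z^r$ the original unknowns are
integers, and hence so are the others.
\end{proof}

We write $\Phi_a$ for $\Phi$ together with the equation $s_1 = a$.

\subsection{Alternating forms}\label{ss:forms}

Let $\Phi$ be a quadratic system and let $d = 2r+2$. Name the coordinate
functions on $\Q^d$
\[ u_0,u_1,\dots,u_r,\quad v_0,v_1,\dots,v_r. \]
The \emph{forms of $\Phi$} are the alternating forms
\begin{gather}
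u_0 \wedge u_j, \quad v_0 \wedge v_j \qquad (1 \le j \le r), \label{e:A} \\
u_i \wedge v_j - u_j \wedge v_i \qquad (0 \le i < j \le r), \label{e:B}
\end{gather}
together with the form $\sum c_{ij}\,u_i \wedge v_j$ for each equation
\eqref{e:system}. A pair of vectors, or a subgroup of $\Q^d$, is
\emph{isotropic} if all of these forms vanish on it.

\begin{lemma}\label{l:pairs}
Let $x,y \in \Z^d$ be an isotropic pair and let $\delta = (u_0 \wedge v_0)(x,y)$.
\begin{enumerate}
\item If $\delta \ne 0$, then $\Phi$ has a rational solution $s$ such that
$(u_i \wedge v_j)(x,y) = \delta s_is_j$ for $0 \le i,j \le r$. In particular,
$\delta s_is_j$ and $\delta s_i$ are integers.
\item If $\delta = 0$, then $(u_j \wedge v_0)(x,y) = 0$ for all $j$.
\end{enumerate}
Conversely, each rational solution $s$ of $\Phi$ gives the isotropic pair
\[ x_s = (1,s_1,\dots,s_r;\,0,\dots,0), \qquad
   y_s = (0,\dots,0;\,1,s_1,\dots,s_r). \]
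\end{lemma}

\begin{proof}
Identify each coordinate $e$ with the vector $(e(x),e(y)) \in \Z^2$, so that
wedge products become determinants. If $\delta \ne 0$, then \eqref{e:A} gives
$u_j = s_ju_0$ and $v_j = s'_jv_0$, and \eqref{e:B} with $i=0$ gives
$s_j = s'_j$. Thus $u_i \wedge v_j = \delta s_is_j$, and the remaining forms say
that $s$ solves $\Phi$.

Suppose that $\delta = 0$. If $u_0 = 0$, then
$u_j \wedge v_0 = u_0 \wedge v_j = 0$. Otherwise $u_j$ and $v_0$ are both
parallel to $u_0$. The converse is a direct substitution.
\end{proof}

The next lemma detects integer solutions without prescribing a non-zero value
for any form. Let $W_1 \subseteq \Z^d$ consist of the vectors supported on the
coordinates $u_1,\dots,u_r$, and let $W_2$ consist of those supported on
$v_1,\dots,v_r$. Both subgroups are isotropic.

\begin{lemma}\label{l:three}
If $s$ is an integer solution of $\Phi$, then $W_0 = \Z x_s + \Z y_s$ is
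isotropic and $\Z^d = W_0 \oplus W_1 \oplus W_2$. Conversely, if $\Z^d$ is the
sum of three isotropic subgroups, then $\Phi$ has an integer solution.
\end{lemma}

\begin{proof}
The first statement is clear. For the second, call an isotropic subgroup $W$
\emph{framed} if $u_0$ or $v_0$ is non-zero on it. We claim that then $W$ has
rank at most 2. Say that $u_0 \ne 0$ on $W$. By \eqref{e:A}, each $u_j$ is
proportional to $u_0$ on $W$. If $v_0 \ne 0$ on $W$, then each $v_j$ is likewise
proportional to $v_0$. If $v_0 = 0$ on $W$, then \eqref{e:B} shows that each
$v_j$ is proportional to $u_0$. This proves the claim.

An isotropic subgroup that is not framed lies in $W_1 \oplus W_2$. It is
isotropic for the form
\[ u_1 \wedge v_2 - u_2 \wedge v_1 + u_3 \wedge v_4 - u_4 \wedge v_3, \]
which has rank 8, so its rank is at most $2r-4$. If at least two of the three
given subgroups were framed, then their sum would have rank at most
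$2+2+(2r-4) < d$. So only one is framed, and $(u_0,v_0)$ maps it onto $\Z^2$.
It contains a pair with $\delta = 1$, and Lemma~\ref{l:pairs} gives an integer
solution.
\end{proof}

\section{Topology}

All 3-manifolds are connected and oriented. Homology and cohomology have
integer coefficients unless we say otherwise. We write $F_k$ for the free group
of rank $k$ and $\gamma_i$ for the terms of the lower central series, so that
$\pi_1(N_1) = F_2/\gamma_3$.

\subsection{Nil manifolds}\label{ss:nil}

Let $\xi_1,\xi_2$ be the standard 1-forms on $T^2 = \R^2/\Z^2$, and let
$\alpha = \xi_1 \wedge \xi_2$. For $E \ge 1$, let $N_E \to T^2$ be the
principal $\R/\Z$-bundle with a connection form $\eta$ such that
$d\eta = E\alpha$. We orient $N_E$ by the form $\eta \wedge \alpha$, which has
total volume 1. The \emph{classes} of a map $f:M \to N_E$ are the pullbacks
$x,y \in H^1(M)$ of $[\xi_1]$ and $[\xi_2]$.

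\begin{lemma}\label{l:hopf}
Let $M$ be closed. A pair $x,y \in H^1(M)$ is the pair of classes of a map
$f:M \to N_E$ if and only if $E\,x \cup y = 0$. In that case, represent $x$ and
$y$ by closed 1-forms and choose any $\beta$ with $d\beta = x \wedge y$. Then
\[ \deg f = E\int_M \beta \wedge x \wedge y. \]
\end{lemma}

\begin{proof}
Integrating the two forms gives a map $g:M \to T^2$ with
$g^*\alpha = x \wedge y$. It lifts to $N_E$ exactly when the Euler class pulls
back to zero, and any $f$ with these classes is homotopic to a lift. For a lift,
$\deg f = \int f^*\eta \wedge x \wedge y$. We can replace $f^*\eta$ by
$E\beta$, since their difference is closed and $x \wedge y$ is exact.
\end{proof}

The forms may be piecewise smooth. The lemma shows that the degree depends only
on $(x,y)$, and that it is the same for $(-x,-y)$.

\begin{lemma}\label{l:mirror}
If a closed 3-manifold $M$ has an orientation-reversing homeomorphism $\sigma$
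that acts by $-1$ on $H^1(M)$, then $D(M,N_1) = \{0\}$.
\end{lemma}

\begin{proof}
For any $f:M \to N_1$, we have $\deg f = \deg(f \circ \sigma) = -\deg f$.
\end{proof}

\begin{lemma}\label{l:class3}
Let $M$ be closed, and let $\phi:\pi_1(M) \to F_k/\gamma_4$ be a homomorphism.
Let $x$ and $y$ be the pullbacks of two elements of the standard basis of
$H^1(F_k/\gamma_4)$. Then $x$ and $y$ are the classes of a map $M \to N_1$ of
degree zero.
\end{lemma}

\begin{proof}
By killing the other generators we can assume that $k=2$. The group
$F_2/\gamma_4$ is the fundamental group of a nilmanifold that fibers over $N_1$.
Its invariant 1-forms have a basis $\xi_1,\xi_2,\eta,\zeta_1,\zeta_2$ with
$d\zeta_i = \xi_i \wedge \eta$. So the volume form of $N_1$ pulls back to the
exact form $d(\xi_2 \wedge \zeta_1)$. The map given by $\phi$ factors through
this nilmanifold.
\end{proof}

Now let $N$ be any closed Nil manifold and let $G = \pi_1(N)$. Then $N$ is
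aspherical and has a finite regular cover $N_E$ \cite{Scott}. Let
$P \trianglelefteq G$ be the group of this cover, and write
$p \mapsto \bar p$ for the projection $P \to \pi_1(T^2) = \Z^2$. We set
\[ m = \text{the exponent of $G/P$}, \qquad \kappa = E\,[G:P]. \]
For $N_1$ we take $P = G$, so that $m = \kappa = 1$. We orient $N$ so that the
cover has positive degree. The other orientation is handled by reversing $M$
as well.

Any two elements $p,q \in P$ define a homomorphism $F_2/\gamma_3 \to P$, and
hence a map $j_{p,q}:N_1 \to N$. Apply Lemma~\ref{l:hopf} to its lift to $N_E$,
with $\beta = \det(\bar p,\bar q)\,\eta$. This gives
\begin{equation}\label{e:square}
\deg j_{p,q} = \kappa\det(\bar p,\bar q)^2.
\end{equation}

\subsection{Surface gadgets}\label{ss:gadgets}

A \emph{gadget} in $M$ is a pair $(S,n)$, where $n \in \Z$ and $S$ is a compact,
connected, oriented surface embedded in the interior of $M$, with one boundary
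curve. Let $\lambda$ be the longitude of $\partial S$ given by $S$, and let
$\mu$ be the meridian that crosses $S$ positively. To \emph{apply} the gadget
is to do the Dehn surgery on $\partial S$ that kills $\mu - n\lambda$.

When we apply several gadgets, their surfaces are disjoint. The resulting
manifold $M'$ has $H_1(M') = H_1(M)$, because each $\lambda$ is null-homologous
in the link exterior. The surfaces persist in $M'$, where they are bounded by
the cores of the new solid tori. Applying the gadgets $(S,-n)$ to $M'$ gives
back $M$.

Let $a_1,b_1,\dots,a_h,b_h$ be standard generators of $\pi_1(S)$. Their images
in $\pi_1(M)$ can be prescribed freely, by thickening an embedded wedge of
loops. Finitely many such surfaces can be made disjoint by general position.
The \emph{form} of $S$ is
\[ \omega_S = \sum_k a_k \wedge b_k \in \Lambda^2H_1(M), \]
which we regard as an alternating form on $H^1(M)$. If $f:M \to N$ carries
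$\pi_1(S)$ into $P$, then we also write
\[ \omega_S(f) = \sum_k \det\bigl(\overline{f_*a_k},\overline{f_*b_k}\bigr). \]
Basepoint choices only affect the sign of this integer. If $N = N_1$ and $f$
has classes $x,y$, then $\omega_S(f) = \omega_S(x,y)$.

We call $(S,n)$ \emph{admissible} for $N$ if $m$ divides $n$ and every
homomorphism $\pi_1(M) \to G/P$ is trivial on $\pi_1(S)$. Every gadget is
admissible for $N_1$.

\begin{lemma}\label{l:gadget}
Let $M'$ be obtained from a closed 3-manifold $M$ by applying gadgets
$(S_i,n_i)$ that are admissible for $N$. For every $f:M \to N$ there is an
$f':M' \to N$, and for every $f'$ there is an $f$, such that
\[ \deg f' = \deg f + \kappa\sum_i n_i\,\omega_{S_i}(f)^2. \]
If $N = N_1$, then $f$ and $f'$ have the same classes.
\end{lemma}

\begin{proof}
We first describe a local move for one gadget $(S,n)$. Let $U$ be a regular
neighborhood of $S$, and suppose that $f|_U$ has a lift $g:U \to N_E$. Let $V$
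be a tubular neighborhood of $\partial S$ in the interior of $U$. Since
$\partial S$ is null-homologous in $U$, its image in $T^2$ is null-homotopic.
So after a homotopy supported in $U$, the map $g$ is smooth and sends $V$ into
a single fiber. Then
\[ \omega := \int_S g^*\alpha = \pm\omega_S(f), \]
since this integral is the degree of the induced map $S/\partial S \to T^2$. By
Stokes' theorem, $g(\lambda)$ winds $E\omega$ times around the fiber. The curve
$g(\mu)$ winds zero times.

Let $\theta:U \setminus \operatorname{int}V \to \R/\Z$ vanish outside of a thin
product neighborhood of $S$, and wind once positively across that neighborhood.
It has degree 1 on $\mu$ and degree 0 on $\lambda$. Using the circle action on
$N_E$, define
\[ g' = (nE\omega\,\theta)\cdot g. \]
Then $g'$ sends $\partial V$ into the same fiber, and $g'(\mu - n\lambda)$ winds
zero times. So $g'$ extends over the new solid torus with values in that fiber.
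This gives a map on the surgered neighborhood $U'$. It agrees with $g$ near
$\partial U$, so it defines a map $f'$ to $N$ that equals $f$ outside of $U$.

The difference $\deg f' - \deg f$ is the degree of a map from the closed
manifold $U' \cup -U$ to $N$, and this map lifts to $N_E$. The two solid tori
contribute no volume. Elsewhere
\[ g'^*\alpha = g^*\alpha, \qquad g'^*\eta = g^*\eta + nE\omega\,d\theta. \]
Since $d\theta$ is dual to $S$,
\[ \deg f' - \deg f = [G:P]\,nE\omega\int d\theta \wedge g^*\alpha
   = \kappa n\omega^2. \]
The projection to $T^2$ has not changed on $U \setminus V$. So the move
preserves $\omega$, and it preserves the classes when $N = N_1$.

Given $f$, admissibility provides the lifts, and we perform the move at every
gadget to obtain $f'$.

Conversely, given $f'$, consider the induced homomorphism from the group of the
link exterior to $G/P$. It sends $\mu_i$ and $\lambda_i^{n_i}$ to the same
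element, which is trivial because $m \mid n_i$. So it factors through
$\pi_1(M)$. By admissibility it is trivial on $\pi_1(U_i \setminus V_i)$, which
surjects onto $\pi_1(U_i')$. Thus $f'$ lifts on each $U_i'$. We perform the move
for the gadgets $(S_i,-n_i)$ to obtain $f$.
\end{proof}

The same move makes sense for homomorphisms to other groups.

\begin{lemma}\label{l:survive}
Let $M'$ be obtained from $M$ by applying gadgets $(S_i,n_i)$. Let
$\phi:\pi_1(M) \to G$ be a surjection onto any group, and let
$P \trianglelefteq G$. If $\phi$ sends each $\pi_1(S_i)$ into $P$ and each
$\partial S_i$ into the center of $P$, then $\pi_1(M')$ surjects onto $G$.
\end{lemma}

\begin{proof}
On $\pi_1(U_i \setminus V_i)$, replace $\phi$ by
$c \mapsto \phi(c)\,\phi(\lambda_i)^{n_i(c \cdot S_i)}$, where $c \cdot S_i$ is
the intersection number. This is a homomorphism by centrality. It kills
$\mu_i\lambda_i^{-n_i}$ and agrees with $\phi$ on $\partial U_i$. By van Kampen's
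theorem we obtain a homomorphism on $\pi_1(M')$ that agrees with $\phi$ outside
of the $U_i$. The $U_i$ are neighborhoods of graphs, so the group of their
complement surjects onto $\pi_1(M)$, and hence onto $G$.
\end{proof}

\subsection{Hyperbolization}

Call a gadget \emph{idle} if every loop in its surface is null-homotopic in the
ambient manifold. By Lemma~\ref{l:gadget}, applying an idle gadget $(S,n)$ with
$m \mid n$ does not change $D(M,N)$.

\begin{lemma}\label{l:hyp}
Let $Y$ be a compact 3-manifold whose boundary is empty or a torus, and let
$m \ge 1$. One can compute an idle gadget $(S,n)$ in $Y$, with $n$ a positive
multiple of $m$, whose application makes $Y$ hyperbolic.
\end{lemma}

\begin{proof}
Myers calls a compact, orientable Haken manifold \emph{excellent} if it is
irreducible, boundary-irreducible, atoroidal, anannular, and not a ball. He
proves that a non-empty proper 1-manifold that meets each boundary sphere at
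least twice is homotopic, relative to its ends, to one with excellent exterior
\cite[Thm.~1.1]{Myers}. Apply this to two trivial arcs in the complement of a
ball in $Y$. We obtain a wedge of two null-homotopic loops with excellent
exterior $C$. Thicken the wedge to a one-holed torus $S$.

The exterior of $\partial S$ is obtained from $C$ by gluing together two
one-holed tori in $\partial C$. They have negative Euler characteristic, and
they and the rest of $\partial C$ are incompressible in $C$. Under these
conditions the glued manifold is again excellent \cite[Lem.~2.1]{Myers}. By
Thurston's hyperbolization and Dehn surgery theorems \cite{Thurston}, applying
$(S,n)$ gives a hyperbolic manifold for all large $n$.

Hyperbolicity can be recognized algorithmically \cite{Kuperberg,Lackenby}. So we
can find a suitable gadget, together with its null-homotopies, by exhaustive
search.
\end{proof}

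\subsection{Cup products}

\begin{lemma}\label{l:cup}
Given an integral alternating trilinear form $T$ on $\Z^k$, one can construct a
closed 3-manifold $M$ with $H_1(M) \cong \Z^k$ and triple cup product form $2T$,
such that $D(M,N_1) = \{0\}$.
\end{lemma}

\begin{proof}
Let $T^3 = B \cup B'$ be the standard Heegaard splitting of genus 3. Both
handlebodies carry $H_1(T^3)$ isomorphically, so the maps from $H_1(\partial B)$
to $H_1(B)$ and to $H_1(B')$ have the same kernel. Suppose that $B$ is embedded
in a closed manifold $Y$ with $H_1(Y) \cong \Z^k$, with handles in the classes
$a,b,c$. Replacing $B$ by $B'$ does not change $H_1$. The triple cup product
form is the image of the fundamental class in $H_3(T^k) = \Lambda^3\Z^k$. The
replacement changes it by the image of $\pm[T^3]$, which is
$\pm a \wedge b \wedge c$.

A reflection of $S^1$ times a half-turn of $S^2$ is an orientation-reversing
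involution of $S^1 \times S^2$ with four fixed points. Taking connected sums at
fixed points, we obtain an orientation-reversing involution $\sigma$ of
$Y = \#^k(S^1 \times S^2)$. It has isolated fixed points and acts by $-1$ on
$H_1(Y)$. The cup product form of $Y$ is zero.

Choose embedded handlebodies $B_i$ whose replacements contribute $T$ in total.
By general position, we can make all of the $B_i$ and $\sigma(B_i)$ disjoint.
Replace all of them symmetrically, so that $\sigma$ extends to the resulting
manifold $M$. The contribution of $\sigma(B_i)$ is that of $B_i$, multiplied by
$(-1)^3$ for the action on $H_1$ and by $-1$ for the orientation. So the form
of $M$ is $2T$. Lemma~\ref{l:mirror} gives $D(M,N_1) = \{0\}$.
\end{proof}

\section{Proofs of the theorems}

\subsection{Degree one}

We prove the first statement of Theorem~\ref{th:main}, with the notation of
Section~\ref{ss:nil}. Let $A$ be in $\RE$, and let $\Phi$ be given by
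Lemma~\ref{l:mrdp} for the denominator $m^2$. Given $a \in \Z$, we will
construct a manifold that 1-dominates $N$ if and only if $a \in A$.

Let
\[ M_0 = N \mathbin{\#} \#^{2r}(S^1 \times S^2), \qquad
   \pi_1(M_0) = G * F_{2r}. \]
We assign an element $g_e \in \pi_1(M_0)$ to each coordinate $e$ of $\Z^d$. For
$e = u_0,v_0$, we take elements of $P$ that project to the standard basis of
$\Z^2$. For the other coordinates we take the free generators of $F_{2r}$.

Write each form $\omega$ of $\Phi_a$ as a sum of terms $e \wedge e'$, with
repetition. Choose a surface that has one handle for each term, with generators
representing $g_e^m$ and $g_{e'}^m$. Give it the coefficient $n = 2m$. These
gadgets are admissible, because $m$th powers are trivial in $G/P$. Let $M$ be
the result of applying them.

Let $f:M_0 \to N$ induce the homomorphism $\phi$. Each $\phi(g_e^m)$ lies in
$P$, so we can define $x,y \in \Z^d$ by
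\[ (e(x),e(y)) = \overline{\phi(g_e^m)}. \]
Let $\delta = (u_0 \wedge v_0)(x,y)$. Since $N$ is aspherical, $\deg f$ is the
degree of the self-map of $N$ given by $\phi|_G$. Compose that self-map with
$j_{p,q}$, where $p = g_{u_0}^m$ and $q = g_{v_0}^m$. Then \eqref{e:square}
gives $\kappa m^4\deg f = \kappa\delta^2$. By Lemma~\ref{l:gadget}, $D(M,N)$
therefore consists of the numbers
\[ \frac{\delta^2}{m^4} + 2m\kappa\sum_\omega \omega(x,y)^2, \]
where $\omega$ runs over the forms of $\Phi_a$ and $\phi$ runs over all
homomorphisms.

If this number is 1, then the pair $x,y$ is isotropic and $\delta = \pm m^2$. By
Lemma~\ref{l:pairs}, $\Phi_a$ has a solution in $m^{-2}\Z^r$. This solution is
integral, so $a \in A$.

Conversely, let $s$ be an integer solution of $\Phi_a$. Let $\phi$ be the
identity on $G$, and set
\[ \phi(g_{u_j}) = g_{u_0}^{s_j}, \qquad \phi(g_{v_j}) = g_{v_0}^{s_j}. \]
Then $(x,y) = (mx_s,my_s)$, and the degree is 1. Finally, Lemma~\ref{l:hyp}
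makes $M$ hyperbolic without changing $D(M,N)$. \qed

\subsection{Surface bundles}

We prove the second statement of Theorem~\ref{th:main}. Fix an $\RE$-complete
set $A$ and a system $\Phi$ for it. Let $\Sigma$ be a closed surface of genus
$d+r+1$. Name a symplectic basis of $H_1(\Sigma)$
\[ u_j,u_j^*, \qquad v_j,v_j^*, \qquad w_j,w_j^* \qquad (0 \le j \le r). \]
Let $Z$ be the set of basis elements other than the $u_j$ and $v_j$. The
hyperelliptic involution times a reflection satisfies Lemma~\ref{l:mirror}, so
$D(\Sigma \times S^1,N_1) = \{0\}$.

We use gadgets whose surfaces lie in distinct fibers of $\Sigma \times S^1$.
Applying one of them composes the monodromy with a power of a separating Dehn
twist, so the result is a $\Sigma$-bundle. Any classes $a_1,b_1,\dots,a_h,b_h$
with the standard symplectic intersection numbers are carried by a subsurface
with one boundary curve, because the mapping class group surjects onto the
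integer symplectic group. Thus we can take gadgets with the following forms.
\begin{enumerate}
\item With $n=1$: the form $u_0 \wedge (u_0^* + v_0)$.
\item With $n=2$: the forms $e \wedge e^*$ and $e \wedge (e^* + z)$, for
$e \in \{u_0,v_0\}$ and $z \in Z \setminus \{e^*\}$.
\item With $n=2$: for each form of $\Phi_a$, written as
$\sum_{k=0}^r a_k \wedge b_k$ with $a_k$ and $b_k$ in the span of the $u_j$ and
$v_j$, the form $\sum_k (a_k + w_k) \wedge (b_k + w_k^*)$.
\end{enumerate}
Let $M$ be the result.

Suppose that a map $M \to N_1$ with classes $x,y$ has degree 1. By
Lemma~\ref{l:gadget}, the first form is $\pm1$ on $(x,y)$ and the others vanish.
So $u_0 \wedge v_0$ is $\pm1$, while $u_0 \wedge z$ and $v_0 \wedge z$ vanish for
all $z \in Z$. It follows that $x$ and $y$ vanish on $Z$. The third family now
says that their $u$ and $v$ coordinates form an isotropic pair. By
Lemma~\ref{l:pairs}, $a \in A$.

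Conversely, let $s$ be an integer solution of $\Phi_a$. Extend $x_s$ and $y_s$
by zero on $Z$ to classes on $\Sigma$. They vanish on the Lagrangian spanned by
the starred elements, so their cup product is zero. Hence they are the classes
of a map $\Sigma \times S^1 \to N_1$, and the corresponding map on $M$ has
degree 1.

It remains to make $M$ hyperbolic. The pair $x_s,y_s$ gives a positive degree
for every $s \in \Z^r$, solution or not, so the monodromy $\psi$ is
non-trivial. Let $c$ bound the subsurface with form $u_0 \wedge u_0^*$. The
orbit of $c$ under the Torelli group is dense in the space of projective
measured laminations, on which $\psi$ acts non-trivially. Choose $c'$ in this
orbit close to a filling, uniquely ergodic lamination that $\psi$ moves. Then
$c'$ and $\psi(c')$ fill $\Sigma$. In this situation, Fathi \cite{Fathi} shows
that $\psi$ composed with the $n$th power of the twist along $c'$ is
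pseudo-Anosov for all but finitely many $n$. So one more gadget, with the form
$u_0 \wedge u_0^*$ and a large positive coefficient, makes $M$ hyperbolic
\cite{Thurston}. It does not affect the argument above, and we can find it by
search. \qed

\subsection{Degree sets}\label{ss:sets}

\begin{proposition}\label{p:realize}
Given a quadratic system $\Phi$ and integers $n_0,\dots,n_r$, let
$g(s) = \sum_{j=0}^r n_js_j^2$. One can construct a closed 3-manifold $M$ with
the following properties.
\begin{enumerate}
\item Every non-zero element of $D(M,N_1)$ has the form $\delta^2g(s)$. Here $s$
is a rational solution of $\Phi$, and $\delta$ is a non-zero integer such that
$\delta s_is_j \in \Z$ for $0 \le i,j \le r$.
\item If $s$ is a rational solution and $k$ is a positive integer with
$ks \in \Z^r$, then $k^4g(s) \in D(M,N_1)$.
\end{enumerate}
Moreover, $M$ is obtained by applying gadgets $(S_j,n_j)$, where the surfaces
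and the initial manifold depend only on $\Phi$.
\end{proposition}

\begin{proof}
Let $\omega_1,\dots,\omega_\ell$ be the forms of $\Phi$, and let
$z_1,\dots,z_\ell$ be the coordinates of $\Z^\ell$. Apply Lemma~\ref{l:cup} to
the form
\[ T = \sum_i z_i \wedge \omega_i \quad\text{on}\quad \Z^d \oplus \Z^\ell \]
to obtain $M_0$. By Lemma~\ref{l:hopf} and Poincar\'e duality, a pair $x,y$ comes
from a map $M_0 \to N_1$ exactly when $T(x,y,\cdot) = 0$. Evaluating on the basis
of $\Z^\ell$ shows that the $\Z^d$ components of such a pair are isotropic.
Conversely, every isotropic pair in $\Z^d \oplus 0$ satisfies
$T(x,y,\cdot) = 0$.

Let $S_j$ have the form $u_j \wedge v_0$, and apply the gadgets $(S_j,n_j)$.
Since $D(M_0,N_1) = \{0\}$, Lemma~\ref{l:gadget} says that the degree for the
pair $x,y$ is
\[ \sum_{j=0}^r n_j\,(u_j \wedge v_0)(x,y)^2. \]
Lemma~\ref{l:pairs} gives the first property. The pair $kx_s,ky_s$ gives the
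second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sets}]
Let $\Phi$ be a system for $A$. We adjoin three unknowns $t_1,t_2,t_3$ and write
$q = t_1^2 + t_2^2 - t_3^2$. Every odd integer is a difference of two squares,
so $q$ takes every integer value.

For part 1, adjoin the equation $q = s_1$ and apply
Proposition~\ref{p:realize} with $g = q$. Integer solutions show that
$A \subseteq D(M,N_1)$. A non-zero degree is a product of two integers,
$\delta\cdot(\delta s_1)$. Since
\[ (\delta s_1)^2 = \delta\cdot(\delta s_1^2), \]
every prime that divides $\delta$ also divides $\delta s_1$. So if the degree is
squarefree, then $\delta = \pm1$. In that case $s$ is integral and the degree is
$s_1 \in A$. Lemma~\ref{l:hyp} makes $M$ hyperbolic.

For part 2, adjoin instead the equation $q = 1 - s_1$, and take $g = ns_0^2 + q$.
As $n$ varies, the manifolds of Proposition~\ref{p:realize} are the fillings
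$X(n)$ of one manifold $X$, namely the exterior of $\partial S_0$ after the
other gadgets are applied. A non-zero degree is again a product of two integers,
\[ \delta\cdot\bigl(\delta(n+1-s_1)\bigr). \]
If it is $\pm1$, then $\delta = \pm1$ and $s$ is integral. Therefore
\begin{equation}\label{e:fill}
1 \in D(X(n),N_1) \iff n \in A, \qquad -1 \in D(X(n),N_1) \iff n+2 \in A.
\end{equation}
Now apply Lemma~\ref{l:hyp} to $X$. The new gadget is idle in every $X(n)$, so
\eqref{e:fill} still holds.
\end{proof}

\subsection{Non-zero degree}

\begin{proof}[Proof of Theorem~\ref{th:nonzero}]
For part 1, we use simplicial volume \cite{Gromov,Thurston:notes}. It is
additive under connected sum, positive for hyperbolic manifolds, and
non-increasing under Dehn filling. A map $f:M \to N$ satisfies
$|\deg f|\cdot\|N\| \le \|M\|$.

Fix an $\RE$-complete set $A_0$, and let $X$ satisfy \eqref{e:fill} for
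$A = 4A_0$. Choose a homology sphere $Y$ with $\|Y\| > \|X\|$, for instance a
connected sum of many hyperbolic homology spheres. Let
\[ N = N_1 \mathbin{\#} Y, \qquad M_a = X(4a) \mathbin{\#} Y. \]
If $a \in A_0$, then $X(4a)$ 1-dominates $N_1$, and so $M_a$ 1-dominates $N$.

Conversely, suppose that $f:M_a \to N$ has non-zero degree. Since
$\|M_a\| < 2\|Y\| \le 2\|N\|$, the degree is $\pm1$. Collapsing $Y$ in the target
gives a map $M_a \to N_1$ of degree $\pm1$. This map is trivial on the perfect
group $\pi_1(Y)$, and $N_1$ is aspherical. So it factors up to homotopy through
$X(4a)$. Since $4a+2 \notin A$, \eqref{e:fill} gives $a \in A_0$.

For part 2, first make a given polynomial system into a quadratic system
$\Phi$, and apply Proposition~\ref{p:realize} with $g = s_0^2 = 1$. The resulting
manifold dominates $N_1$ if and only if $\Phi$ has a rational solution.

In the other direction, let $M$ be triangulated. Identify rational simplicial
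cochains with their Whitney forms. If $x$ and $y$ are 1-cocycles, then
$x \wedge y$ has constant coefficients on each simplex, so it is again a Whitney
form. If it is exact, then it has a rational Whitney primitive. Consider the
system
\[ dx = dy = 0, \qquad d\beta = x \wedge y, \qquad
   t\int_M \beta \wedge x \wedge y = 1. \]
It is a computable polynomial system in the 1-cochains $x,y,\beta$ and the
scalar $t$. By Lemma~\ref{l:hopf}, a map of non-zero degree gives a rational
solution. Conversely, given a solution, we can multiply $x$ and $y$ by a
positive integer so that they are integral and their integral cup product
vanishes. Lemma~\ref{l:hopf} then gives a map of non-zero degree.
\end{proof}

\subsection{Homology spheres}

We prove Theorem~\ref{th:quotient}. As a warm-up, we treat a nilpotent target
without the restriction on homology. Given a quadratic system, apply gadgets
to $\#^d(S^1 \times S^2)$ with the forms of the system and positive
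coefficients. Call the result $M$, and let
\[ P = F_2/\gamma_4 \times F_r/\gamma_4 \times F_r/\gamma_4. \]
A surjection $\pi_1(M) \to P$ splits $H^1(M) = \Z^d$ into three summands. They
are isotropic by Lemmas~\ref{l:class3} and \ref{l:gadget}, so the system has an
integer solution by Lemma~\ref{l:three}. Conversely, an integer solution gives a
surjection $F_d \to P$ with the summands $W_0,W_1,W_2$. Isotropy puts the
boundary of each gadget in $\gamma_3P$, which is central, so
Lemma~\ref{l:survive} applies.

We now carry out this argument in a finite cover of a homology sphere. Fix an
$\RE$-complete set $A$, and let $\Phi$ be given by Lemma~\ref{l:mrdp} for the
denominator 60. Let $\Psi_a$ be the system $\Phi_a(s/60)$, with denominators
cleared. If $a \in A$, then $\Psi_a$ has a solution in $60\Z^r$. If
$a \notin A$, then $\Psi_a$ has no integer solution. From now on, isotropy
refers to $\Psi_a$.

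\smallskip\noindent\emph{Step 1: The group.}
Let $J = \Alt(5)$, which has order 60 and exponent 30. Let $\cE$ be the set of
coordinates of $\Z^d$, and let $L$ be the free abelian group on $\cE$. Partition
$\cE$ into
\[ \cE_0 = \{u_0,v_0\}, \qquad \cE_1 = \{u_1,\dots,u_r\}, \qquad
   \cE_2 = \{v_1,\dots,v_r\}. \]
Let $\Gamma$ be the free product of $J$ with copies $J_e$ of $J$ for
$e \in \cE$. We write $h_e \in J_e$ for the copy of $h \in J$. Let $K$ be the
kernel of the folding map $\Gamma \to J$. It is free, and its Euler
characteristic shows that its rank is $59d$.

Let $I \subseteq \Z[J]$ be the augmentation ideal. There is a homomorphism
\[ \Gamma \to (I \otimes L) \rtimes J, \qquad
   h \mapsto (0,h), \qquad h_e \mapsto ((1-h) \otimes e,\,h). \]
It maps $K$ onto $I \otimes L$. Since the ranks agree, it identifies
\[ H_1(K) = I \otimes L, \qquad H^1(K) = \Hom(I,\Z^d). \]

Define $\Gamma_k = K_k \rtimes J$ in the same way, using $\cE_k$ in place of
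$\cE$. Let
\[ P_k = K_k/\gamma_4K_k, \qquad P = P_0 \times P_1 \times P_2, \qquad
   G = P \rtimes J. \]
Then $G$ is finitely presented and virtually nilpotent, and it does not depend
on $a$. Folding the other factors onto $J$ gives retractions
$\Gamma \to \Gamma_k$, and together they give $\phi_0:\Gamma \to G$. It induces
an isomorphism $H_1(K) \to H_1(P)$.

\smallskip\noindent\emph{Step 2: The manifold.}
Let $M_0$ be a connected sum of $d+1$ Poincar\'e spheres, and let
$\pi = \pi_1(M_0)$. Dividing each free factor by its center gives a surjection
$\pi \to \Gamma$. Let $\pi'$ be the preimage of $K$. The kernel of this
surjection is generated by torsion elements, so $H^1(\pi') = \Hom(I,\Z^d)$. Let
$\pi'' \le \pi'$ be the intersection of the kernels of all homomorphisms
$\pi \to J$. It is a normal subgroup of finite index in $\pi$.

Averaging over $\pi'/\pi''$ defines a projection $\pr$ of $H^1(\pi'';\Q)$ onto
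$H^1(\pi';\Q)$. Let $C$ be its kernel. Fix an element of a basis of $I$, and let
\[ \ev:\Hom(I,\Q^d) \to \Q^d \]
be evaluation at that element. It maps $H^1(\pi')$ onto $\Z^d$. We consider two
families of alternating forms on $H^1(\pi'';\Q)$:
\begin{enumerate}
\item the forms of $\Psi_a$, pulled back by $\ev \circ \pr$;
\item a basis for the alternating forms on $C$, pulled back by $1 - \pr$.
\end{enumerate}
A positive multiple of each of these forms is a sum $\sum a_k \wedge b_k$ with
$a_k,b_k \in \pi''$. Choose a surface in $M_0$ with these generators, and give it
the coefficient 30. Let $M$ be the result of applying all of these gadgets. It
is a homology 3-sphere.

The meridians and longitudes of the gadgets are trivial in $\pi/\pi''$. So the
covers of $M_0$ given by $\pi'$ and $\pi''$ correspond to regular covers
$\hat M$ and $\tilde M$ of $M$, with the same deck groups. These covers are
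obtained from those of $M_0$ by applying all lifts of the gadgets. In particular
$H^1(\hat M) = H^1(\pi')$ and $H^1(\tilde M) = H^1(\pi'')$, equivariantly.

\smallskip\noindent\emph{Step 3: A solution gives a surjection.}
Suppose that $a \in A$, and let $s \in 60\Z^r$ solve $\Psi_a$. Let
$\nu = \sum_{h \in J}h$, so that $60 - \nu \in I$. Define an endomorphism $\psi$
of $\Gamma$ as follows. It fixes $J$, $J_{u_0}$, and $J_{v_0}$. For $j \ge 1$, it
conjugates $J_{u_j}$ and $J_{v_j}$ by elements of $K$ with the homology classes
\[ \tfrac{s_j}{60}\,(60-\nu) \otimes u_0 \qquad\text{and}\qquad
   \tfrac{s_j}{60}\,(60-\nu) \otimes v_0. \]
Conjugating $h_e$ by an element with class $w$ adds $(1-h)w$ to its first
coordinate in $(I \otimes L) \rtimes J$. Since $(1-h)\nu = 0$, the map $\psi$
acts on $H_1(K) = I \otimes L$ by
\[ u_j \mapsto u_j + s_ju_0, \qquad v_j \mapsto v_j + s_jv_0 \qquad (j \ge 1). \]
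This is an automorphism. As $P$ is nilpotent, $\phi_0 \circ \psi$ maps $K$ onto
$P$, and it gives a surjection $\phi:\pi \to G$.

With the notation of Lemma~\ref{l:three}, we have
$\phi^*H^1(P_k) = \Hom(I,W_k)$. Both families of forms vanish on this subgroup.
So the boundary of each gadget maps trivially to
$\gamma_2P_k/\gamma_3P_k = \Lambda^2H_1(P_k)$ for each $k$. It therefore maps
into the center of $P$. By Lemma~\ref{l:survive}, $\pi_1(M)$ surjects onto $G$.

\smallskip\noindent\emph{Step 4: A surjection gives a solution.}
Let $\phi:\pi_1(M) \to G$ be a surjection. Its composition with $G \to J$ kills
the meridian of each gadget, which is a 30th power in $\pi_1(M)$. So this
composition comes from a surjection $\rho:\pi \to J$. Since $\rho$ kills
$\pi''$, the map $\phi$ carries $\pi_1(\tilde M)$ onto a subgroup of finite index
in $P$. Hence $H^1(P_k)$ pulls back injectively to a subgroup
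$U_k \subseteq H^1(\pi'')$. This subgroup is invariant under $\pi$, which acts on
it through $\rho$.

We claim that both families of forms vanish on $U_k$. Let $x$ and $y$ be two
elements of its standard basis. By Lemma~\ref{l:class3}, they are the classes of
a map $\tilde M \to N_1$ of degree zero. Every map from the $\pi''$ cover of
$M_0$ to $N_1$ also has degree zero, since $\pi''$ is virtually free and so
$H_3(\pi'';\Q) = 0$. Lemma~\ref{l:gadget} now says that a positive combination
of the squares $\omega_{\tilde S}(x,y)^2$ is zero, where $\tilde S$ runs over
the lifted surfaces. This proves the claim.

Suppose that $\ker\rho \ne \pi'$. Since $J$ is simple, $\rho(\pi') = J$. A
$\pi'$-invariant vector in $U_k \otimes \Q$ is then $\pi$-invariant, so it is zero
because $H^1(\pi;\Q) = 0$. Thus $\pr(U_k) = 0$ and $U_k \subseteq C$. But $U_k$
has rank at least 2, so the second family of forms does not vanish on it. This
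is a contradiction.

So $\ker\rho = \pi'$, and $\phi$ maps $\pi_1(\hat M)$ onto $P$. Both groups have
first Betti number $59d$, so
\[ H^1(\pi') = U_0 \oplus U_1 \oplus U_2. \]
Applying $\ev$ expresses $\Z^d$ as a sum of three subgroups, and they are
isotropic by the first family of forms. By Lemma~\ref{l:three}, $\Psi_a$ has an
integer solution. Hence $a \in A$.

\smallskip\noindent\emph{Step 5: Hyperbolicity.}
Apply Lemma~\ref{l:hyp} to $M$ with $m = 30$. By general position, the new
surface can be isotoped off of the other gadgets, so that it is also a gadget in
$M_0$. Its loops are null-homotopic in $M$. So they lie in $\pi''$, and their
lifts are null-homologous. We have thus only added the zero form to the list in
Step 2, with a coefficient that is a positive multiple of 30. Steps 3 and 4
apply unchanged. \qed

\section{Final remarks and questions}

\subsection{Other targets}

It would be interesting to know exactly which targets $N$ make 1-domination
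undecidable. The answer depends on more than having a nilpotent fundamental
group, since the case of $T^3$ is easy. A manifold $M$ 1-dominates $T^3$ if and
only if the values of its triple cup product form $T$ generate $\Z$. Indeed, in
that case Smith normal form gives an $x$ such that $T(x,\cdot,\cdot)$ is
primitive, and a primitive alternating form takes the value 1.

We have not treated Sol targets. There the classes $x$ and $y$ are replaced by
twisted cohomology classes, and the equations become exponential.

\subsection{Prime targets and non-zero degree}

The target in part 1 of Theorem~\ref{th:nonzero} is a connected sum. For prime
targets, we have only shown that domination is at least as hard as Hilbert's
tenth problem over $\Q$. For $N_1$ this is the exact answer. The reason is that
$N_1$ has self-covers that clear denominators.

\subsection{Other groups}

The group in Theorem~\ref{th:quotient} is not a 3-manifold group. Our methods
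do not settle whether one can decide if there is a surjection between two given
3-manifold groups. A degree-one map induces a surjection, but in our
constructions there are many other surjections. We also do not know whether it
is decidable if a 3-manifold group has an irreducible representation in
$\mathrm{SL}(n,\Z)$, for a fixed large $n$.

\end{document}
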